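\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Finite group actions on CAT(0) four-manifolds]{Linearity of finite isometry groups\\ of CAT(0) four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite group of isometries of a $\CAT(0)$ topological manifold of dimension at most four is topologically conjugate to a linear group, and that the conjugacy can be chosen to extend to the ideal boundary. The bound on the dimension is optimal. We obtain a local version for arbitrary upper curvature bounds and a $C^0$-rigidity theorem for finite group actions on the three-sphere.
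\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
For a $\CAT(0)$ manifold $X$, let $\bar X=X\cup\partial_\infty X$ be its compactification by the ideal boundary. Our main result is:

\begin{thm}\label{thm: main}
Let a finite group $G$ act by isometries on a complete $\CAT(0)$ space $X$ which is a topological manifold of dimension $n\le4$. Then $\bar X$ is equivariantly homeomorphic to the closed unit ball of an orthogonal representation of $G$ on $\R^n$.
\end{thm}

If $X$ is Riemannian, this is the classical consequence of the Cartan--Hadamard theorem: the exponential map at a fixed point linearizes the action. M.~Gromov asked whether nonpositively curved simply connected manifolds remain Euclidean when the metric is singular, \cite{Gro}. The answer is negative for $n\ge5$, \cite{DJ}. It is positive for $n=4$ by a theorem of A.~Lytchak, K.~Nagano and S.~Stadler, \cite{LNS}, who also identify $\bar X$ with a ball. Their work builds on that of P.~Thurston, \cite{Thu}, and has been extended to Busemann spaces by T.~Fujioka and S.~Gu, \cite{FG}. These theorems concern the case of the trivial group. Theorem~\ref{thm: main} settles the equivariant form of Gromov's question for $\CAT(0)$ manifolds and all finite groups, orientation preserving or not. Groups of positive dimension are not treated here.

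Already the local structure of the action is at issue, since isometries of a singular metric are a priori only homeomorphisms of the underlying manifold.

\begin{thm}\label{thm: local}
Let $X$ be a topological manifold of dimension $n\le4$ with a metric of curvature bounded above. Then every isometric action of a finite group on $X$ is locally linear.
\end{thm}

Both theorems fail for every $n\ge5$, even for involutions of $\CAT(0)$ spaces homeomorphic to $\R^n$; see Example~\ref{exmp: five}.

The proofs have a geometric and a topological part. The geometric part shows that the action is locally linear on \emph{every} distance sphere around a fixed point. The topological part allows us to assemble these spheres.

\begin{thm}\label{thm: rigid}
Let $n\in\{2,3\}$ and let $\beta_j$ be locally linear actions of a finite group $G$ on $\Sph^n$ which converge uniformly to a locally linear action $\alpha$. Then, for large $j$, there are homeomorphisms $h_j$ of $\Sph^n$, converging uniformly to the identity, with $\beta_j=h_j\alpha h_j^{-1}$.
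\end{thm}

\subsection{Related results and obstacles}
Without a curvature assumption, finite group actions in these dimensions can be far from linear. R.~H.~Bing found an involution of $\Sph^3$ whose fixed set is a wild sphere, \cite{Bing}. The counterexamples to the four-dimensional Smith conjecture, \cite{Gif}, give smooth cyclic actions on $\R^4$ which fix a knotted plane.

The fixed set of an isometry of a $\CAT(0)$ space is convex, but convexity does not prevent knotting. M.~Davis, T.~Januszkiewicz and J.-F.~Lafont constructed $\CAT(0)$ four-manifolds containing flat planes which are knotted at infinity, \cite{DJL}. By Theorem~\ref{thm: main}, such a plane is never the fixed set of a finite group of isometries.

For smooth actions and $C^1$-convergence, Theorem~\ref{thm: rigid} is classical in all dimensions, see \cite{GK}. Conjugacy of $C^0$-close actions has been studied by A.~Edmonds, \cite{Ed76}, \cite{Ed79}. We claim no novelty for $n=2$, which is included because the same argument covers it. For $n=3$ the assumption on the limit cannot be dropped, since every wild action is a uniform limit of smooth ones, \cite{Par}. For this reason it would not be enough to control a dense set of distance spheres.

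Several techniques are borrowed. Retractions onto level sets of distance functions, and their use to recognize cones, come from the theory of strainer maps in \cite{LN19}, \cite{LN22}. The idea of slicing a large ball by small spheres and reaching its boundary through duality is from \cite{LNS}; compare \cite{Thu}, \cite{FG}. The patching of local conjugacies follows the gluing argument in Perelman's stability theorem, \cite{Kap}, and rests on \cite{Sie}.

\subsection{Two consequences}
A properly discontinuous action has finite stabilizers. Thus Theorem~\ref{thm: local} gives:

\begin{cor}
Let a group $\Gamma$ act properly discontinuously by isometries on a topological four-manifold $X$ with an upper curvature bound. Then $X/\Gamma$ is a topological orbifold.
\end{cor}

If a hyperbolic group acts geometrically on a $\CAT(0)$ space, its Gromov boundary is equivariantly homeomorphic to the ideal boundary of that space. Hence Theorem~\ref{thm: main} yields a restriction which depends only on the group.

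\begin{cor}
If a hyperbolic group $\Gamma$ acts geometrically on a $\CAT(0)$ topological four-manifold, then the action of each finite subgroup on $\partial\Gamma$ is conjugate to an orthogonal action on $\Sph^3$.
\end{cor}

\subsection{Plan of the paper}
Section~\ref{sec: prel} collects the results which we quote. Theorem~\ref{thm: rigid} is proved in Section~\ref{sec: rigid}, without any use of curvature. In Section~\ref{sec: spheres} we show that the actions on distance spheres are locally linear. The two parts are combined in Section~\ref{sec: end}.

\section{Preliminaries}\label{sec: prel}
\subsection{Conventions}
The distance function from $p$ is written $d_p$. The symbols $B_r(p)$, $\bar B_r(p)$, $B_r^*(p)$ and $S_r(p)$ stand for the open ball, the closed ball, the punctured open ball and the distance sphere. The sphere $\Sph^n$ carries the round metric. Convergence of maps means uniform convergence.

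All groups acting below are finite. An action of $G$ on a manifold is \emph{locally linear} if each point $x$ has an open $G_x$-invariant neighborhood which is equivariantly homeomorphic to a representation of the stabilizer $G_x$.

\subsection{Distance spheres}
General references are \cite{BH} and \cite{LN19}. Let $X$ be a topological manifold with curvature bounded above. Then geodesics in $X$ are locally extendable. In a sufficiently small ball, and globally if $X$ is $\CAT(0)$, geodesics are unique and depend continuously on their ends, distance functions are convex, and closed balls are strictly convex. The tangent cone $T_xX$ is the Euclidean cone over the compact space of directions at $x$. By \cite[Section 5]{LN19}, as $t\to0$,
\begin{equation}\label{eq: log}
\sup_{y,z\in B_t(x)}\bigl|d(y,z)-d(\log_xy,\log_xz)\bigr|=o(t).
\end{equation}

\begin{thm}\label{thm: bundle}
Let $X$ be a topological four-manifold with an upper curvature bound and let $p\in X$.
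\begin{enumerate}
\item For all small $R>0$, the map $d_p:B_R^*(p)\to(0,R)$ is a trivial bundle with fiber $\Sph^3$.
\item If $X$ is complete and $\CAT(0)$, the same holds for $R=\infty$.
\item In the situation of \textup{(2)}, each geodesic contraction $S_s(p)\to S_r(p)$, $0<r\le s$, is a uniform limit of homeomorphisms.
\end{enumerate}
\end{thm}

Statement (1) is contained in the proof of \cite[Theorem 6.5]{LN22}, together with the Poincar\'e conjecture. Statement (2) is proved in \cite{LNS}. For (3), the contraction is surjective and has acyclic fibers, \cite[Corollary 2.10]{Thu}. Such a map between three-spheres is cellular, \cite{McM}, and therefore a limit of homeomorphisms, \cite{Arm}.

\subsection{Actions in low dimensions}
\begin{thm}\label{thm: lin}
Every action of a finite group on $\Sph^1$ or $\Sph^2$ is conjugate to an orthogonal action. Every locally linear action of a finite group on a closed three-manifold is smoothable, and on $\Sph^3$ it is conjugate to an orthogonal action.
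\end{thm}

The first statement is classical, see \cite{Kol}. Smoothability is proved in \cite{KL}, and the linearity of smooth actions in \cite{DL}.

\begin{cor}\label{cor: ball}
Let $G$ act on a closed ball $P$ of dimension $2$ or $3$. Assume that the action is locally linear in the interior and that $\partial P$ has an equivariant collar. Then $P$ is equivariantly the cone over $\partial P$.
\end{cor}

\begin{proof}
The action of $G\times\Z_2$ on the double of $P$ is locally linear, so we may assume it to be orthogonal. The factor $\Z_2$ acts by a reflection. Thus $P$ is a $G$-invariant hemisphere.
\end{proof}

We need the equivariant Dehn lemma of Meeks and Yau in the general form proved in \cite{Ed86}.

\begin{thm}\label{thm: dehn}
Let $G$ act piecewise linearly on a compact three-manifold $N$. Let $c\subset\partial N$ be an invariant PL simple closed curve, transverse to the set of points with nontrivial stabilizer. If $c$ is null-homotopic in $N$, then it bounds an invariant, properly embedded PL disk.
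\end{thm}

The next statement is a special case of the theorem of R.~Craggs, \cite{Cra}.

\begin{thm}\label{thm: craggs}
If tame embeddings $\Sph^2\to\Sph^3$ converge to the standard inclusion, then all but finitely many of them extend to homeomorphisms of $\Sph^3$, and the extensions can be chosen to converge to the identity.
\end{thm}

\subsection{Deformation of embeddings}
We use L.~Siebenmann's deformation theorem in an equivariant form.

\begin{thm}\label{thm: sieb}
Let $G$ act orthogonally on $\Sph^n$. Let $K\subset U\subset\Sph^n$ be invariant, with $K$ compact and $U$ open. Let $\varphi_j:U\to\Sph^n$ be equivariant open embeddings converging to the inclusion. Then, for large $j$, there are equivariant isotopies $\psi_j^s$ of $\Sph^n$, $s\in[0,1]$, such that
\[
\psi_j^0=\id,\qquad \psi_j^1|_K=\varphi_j|_K,\qquad \sup_s d(\psi_j^s,\id)\to0.
\]
\end{thm}

Indeed, the orbit space is a polyhedron, and the images of the fixed sets of subgroups are subpolyhedra. The corresponding statement for embeddings which respect these subpolyhedra is proved in \cite[Sections 2 and 4]{Sie}. The resulting isotopies lift by the covering homotopy theorem, \cite[II.7]{Bre}, and the lifts have small tracks because $G$ is finite. We may take $K$ to be a finite union of closed balls. On each of the finitely many components of its principal part, $\psi_j^1$ and $\varphi_j$ differ by an element of $G$. Since both maps tend to the inclusion, they agree for large $j$.

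The case $K=\Sph^n$ shows that the group of equivariant homeomorphisms of $\Sph^n$ is locally path connected.

\subsection{Convergence of surfaces}
The following lemma belongs to the classical theory of regular convergence, compare \cite{Beg}.

\begin{lem}\label{lem: surf}
Let closed surfaces $Z_j$ in a metric space converge in the Hausdorff sense to a closed surface $Z$. Assume that for each $\epsilon>0$ there is $\delta>0$ such that, for all large $j$ and all $z\in Z_j$, the inclusion
\[
Z_j\cap B_\delta(z)\to Z_j\cap B_\epsilon(z)
\]
vanishes on reduced $\Z_2$-homology in degrees $0$ and $1$. Then, for large $j$, there are homeomorphisms $Z\to Z_j$ converging to the inclusion of $Z$.
\end{lem}

\begin{proof}
By Hausdorff convergence and the assumption in degree $0$, the diameters of the components of $Z_j$ are bounded below for large $j$. So, for small $\delta$, the open surface $V=Z_j\cap B_\delta(z)$ has no closed component and is aspherical. Its mod $2$ intersection form vanishes, hence it is planar. A simple closed curve which is null-homologous in $V$ therefore bounds a disk in $V$. Applying the assumption twice, we find that it holds with all homotopy groups in place of the two homology groups.

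Let $f_j:Z_j\to Z$ be the restriction of a neighborhood retraction onto $Z$. Extension over the skeleta of fine triangulations gives maps $g_j:Z\to Z_j$ tending to the inclusion, and homotopies $g_jf_j\simeq\id$ and $f_jg_j\simeq\id$ whose tracks have diameters tending to zero. By the two-dimensional $\alpha$-approximation theorem, \cite{Jak}, such controlled homotopy equivalences $f_j$ lie at distance $o(1)$ from homeomorphisms. Their inverses are the required maps.
\end{proof}

\section{Nearby actions on spheres}\label{sec: rigid}
\subsection{Reflections}
We begin with the case in which the fixed set is largest.

\begin{lem}\label{lem: refl}
Theorem~\ref{thm: rigid} holds if $G=\Z_2$ and $\alpha$ is the reflection in an equator $\Phi\subset\Sph^n$.
\end{lem}

\begin{proof}
We identify the actions with their generators and put $\delta_j=d(\alpha,\beta_j)$. For large $j$, the involution $\beta_j$ reverses the orientation.

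We claim that it is conjugate to a reflection. Otherwise, by Theorem~\ref{thm: lin}, it has no fixed point if $n=2$ and two if $n=3$. Moreover, the complement of its fixed set maps equivariantly to $\Sph^2$ with the antipodal action. Choose $y\in\Phi$ at distance at least $1$ from the fixed set. We have $\beta_j(\bar B_a(y))\subset\bar B_{a+\delta_j}(y)$ for all $a$. Start with the equivariant map $\Sph^0\to\{y,\beta_jy\}$. Extend it three times, each time by coning to $y$ on one hemisphere and by equivariance on the other. This gives an equivariant map from the antipodal $\Sph^3$ with image in $\bar B_{4\delta_j}(y)$. For large $j$ this contradicts the Borsuk--Ulam theorem.

Thus the fixed set $Z_j$ of $\beta_j$ is a tame $(n-1)$-sphere, and $\beta_j$ exchanges the two balls $D_j^\pm$ which it bounds. Every point of $Z_j$ is $\delta_j$-close to $\Phi$. For $y\in\Phi$, the segment from $y$ to $\beta_jy$ meets $Z_j$. Hence $Z_j\to\Phi$ in the Hausdorff sense. As $\beta_j$ almost exchanges the two poles, we may assume that $D_j^+$ contains the upper pole and $D_j^-$ the lower one.

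Let $z\in Z_j$, let $a>0$ be small, and put $B=B_a(z)$ and $B'=B_{a+2\delta_j}(z)$. Then $\beta_j(B)\subset B'$. Composing a contraction of $B$ with the folding retraction $\Sph^n\to D_j^\pm$, we see that $B\cap D_j^\pm$ is contractible in $B'\cap D_j^\pm$. Since $B'$ is acyclic, the Mayer--Vietoris map
\[
\tilde H_i(B'\cap Z_j)\to\tilde H_i(B'\cap D_j^+)\oplus\tilde H_i(B'\cap D_j^-)
\]
is injective, with any coefficients. So $B\cap Z_j\to B'\cap Z_j$ vanishes on reduced homology.

It follows that there are homeomorphisms $h_j$ from the closed upper hemisphere onto $D_j^+$ which converge to the inclusion. For $n=3$, apply Lemma~\ref{lem: surf} and Theorem~\ref{thm: craggs}. For $n=2$, the Jordan curves $Z_j$ are uniformly locally connected, so the Riemann maps normalized at the upper pole converge uniformly up to the boundary, \cite[Corollary 2.4]{Pom}. On the lower hemisphere we extend $h_j$ by $\beta_jh_j\alpha$.
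\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem~\ref{thm: rigid}]
By Theorem~\ref{thm: lin}, we may assume that $\alpha$ is orthogonal. By Newman's theorem, \cite[III.9]{Bre}, the kernel of $\alpha$ acts trivially under $\beta_j$ for large $j$. So we may assume that $\alpha$ is effective. We use induction on $|G|$ and suppose that $G$ is nontrivial. The fixed set $\Phi$ of $\alpha$ is empty or a great sphere of dimension less than $n$.

Call an $\alpha$-invariant compact set $K$ \emph{good} if it has an invariant open neighborhood $U$ admitting, for large $j$, open embeddings $e_j:U\to\Sph^n$ which converge to the inclusion and satisfy $e_j\alpha(g)=\beta_j(g)e_j$ for all $g\in G$. By a degree argument, $e_j(U)$ then eventually contains any given compact subset of $U$.

\emph{Step 1}: The union of two good sets $K_1,K_2$ is good.

Let $e_j$ and $e_j'$ be the embeddings, defined on $U_1$ and $U_2$. Choose an invariant compact neighborhood $K\subset U_1\cap U_2$ of $K_1\cap K_2$. For large $j$, the maps $(e_j')^{-1}e_j$ are defined on a fixed neighborhood of $K$. They commute with $\alpha$ and converge to the inclusion. By Theorem~\ref{thm: sieb}, they agree on $K$ with $\alpha$-equivariant homeomorphisms $\psi_j\to\id$ of $\Sph^n$.

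Choose invariant open sets $V_i\supset K_i$, relatively compact in $U_i$, with $V_1\cap V_2\subset K$. The maps $e_j|_{V_1}$ and $e_j'\psi_j|_{V_2}$ fit together to equivariant local homeomorphisms converging to the inclusion. On a slightly smaller neighborhood of $K_1\cup K_2$ they are injective for large $j$. Indeed, two points with the same image are close to each other and thus lie in a common $V_i$.

\emph{Step 2}: Every invariant compact subset of $\Sph^n\setminus\Phi$ is good.

Let $x\notin\Phi$. Its stabilizer $H$ is a proper subgroup. By induction, there are homeomorphisms $k_j\to\id$ conjugating $\alpha|_H$ to $\beta_j|_H$. Let $B$ be a ball around $x$ whose distinct translates have disjoint closures. For large $j$, the formula
\[
e_j(\alpha(g)y)=\beta_j(g)k_j(y),\qquad g\in G,\ y\in B,
\]
defines an equivariant open embedding of $\alpha(G)B$, and these embeddings converge to the inclusion. Thus the orbit of $x$ has a good neighborhood, and Step 1 applies.

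If $\Phi$ is empty, we are done. If $\dim\Phi=n-1$, we use Lemma~\ref{lem: refl}. In the two remaining cases we fix a small $\rho>0$ and construct, for all large $j$, a conjugacy which moves points by at most $100\rho$. A diagonal argument then completes the proof. Let $N_\rho$ be the closed $\rho$-neighborhood of $\Phi$ and put $K=\Sph^n\setminus\inter N_\rho$. Let $e=e_j$ be the embedding given by Step 2 on the larger set $\Sph^n\setminus\inter N_{\rho/4}$. We have to extend $e|_K$ over $N_\rho$.

\emph{Step 3}: The case $\dim\Phi=0$.

The set $e(\partial K)$ consists of two $\beta_j$-invariant, equivariantly bicollared spheres. By the Schoenflies theorem, the closure of $\Sph^n\setminus e(K)$ consists of two balls, one in each component of $N_{2\rho}$. They are invariant, so they are equivariant cones by Corollary~\ref{cor: ball}. We extend $e|_K$ conically.

\emph{Step 4}: The case $n=3$ and $\dim\Phi=1$.

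Here $G\subset O(2)$ preserves each meridian disk of the solid torus $N_\rho$. The set $N'=\Sph^3\setminus e(\inter K)$ is a compact $\beta_j$-invariant manifold with equivariantly collared boundary $e(\partial N_\rho)$. For large $j$,
\[
N_{3\rho/4}\subset N'\subset N_{2\rho}.
\]
Apply Theorem~\ref{thm: lin} to the action of $G\times\Z_2$ on the double of $N'$. This provides $N'$ with an invariant smooth structure, hence with an invariant triangulation.

Choose points $v_1,\dots,v_l$ in cyclic order on $\Phi$, with consecutive distances between $20\rho$ and $40\rho$. Let $\Delta_i$ be the meridian disk of $N_\rho$ centered at $v_i$. The invariant curve $c_i=e(\partial\Delta_i)$ is null-homotopic in $N'\cap B_{2\rho}(v_i)$. To see this, move it along $e(\Delta_i\setminus\inter N_{\rho/2})$ into $N_{3\rho/4}$ and contract it there.

The quotient $\partial N_\rho/G$ is a torus or an annulus, and a homeomorphism of compact surfaces can be made PL by an arbitrarily small isotopy. Lift such an isotopy and absorb it in a collar of $\partial K$ in $K$. In this way we arrange that the $c_i$ are PL and transverse to the fixed curves of the reflections in $G$. They remain null-homotopic in $N'\cap B_{2\rho}(v_i)$.

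The $\beta_j$-orbit of the null-homotopy of $c_i$ has an invariant compact PL manifold neighborhood in $N'$ which lies in $B_{3\rho}(v_i)$. By Theorem~\ref{thm: dehn}, the curve $c_i$ bounds an invariant properly embedded disk $\Delta_i'\subset N'\cap B_{3\rho}(v_i)$. These disks are pairwise disjoint. Using Corollary~\ref{cor: ball}, we extend $e|_K$ by equivariant homeomorphisms $\Delta_i\to\Delta_i'$.

Let $P_i$ be the part of $N_\rho$ between $\Delta_i$ and $\Delta_{i+1}$. The extended map sends $\partial P_i$ to an invariant tame sphere in $B_{50\rho}(v_i)$, which bounds an invariant ball $P_i'\subset B_{50\rho}(v_i)$. The set $e(\inter K)$ is connected, misses this sphere and is not contained in $P_i'$. So it misses $P_i'$. The same holds for the disks other than $\Delta_i'$ and $\Delta_{i+1}'$. Hence $P_i'$ is one of the pieces into which the disks cut $N'$. Every piece is adjacent to one of the annuli of $\partial N'$, so there are no other pieces. The actions on the $P_i'$ are PL. By Corollary~\ref{cor: ball}, our map extends by equivariant homeomorphisms $P_i\to P_i'$. This is the required conjugacy.
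\end{proof}

\subsection{Families of actions}
\begin{cor}\label{cor: family}
Let $n\in\{2,3\}$ and let $I$ be an interval. Let $G$ act on $\Sph^n\times I$, preserving each level and acting locally linearly on it. Then a level preserving homeomorphism conjugates the action to $\alpha\times\id$, for an orthogonal action $\alpha$.
\end{cor}

\begin{proof}
We use the selection argument of \cite{DH}. Let $\beta_t$ be the action on the level $t$. By Theorems~\ref{thm: lin} and~\ref{thm: rigid}, all $\beta_t$ are conjugate to one orthogonal action $\alpha$. Consider the nonempty closed subsets
\[
A_t=\{h:\beta_t=h\alpha h^{-1}\}
\]
of the completely metrizable group of homeomorphisms of $\Sph^n$. By Theorem~\ref{thm: rigid}, they depend lower semicontinuously on $t$. They are left cosets of the centralizer of $\alpha$, which is locally path connected by Theorem~\ref{thm: sieb}. So they form an equi-$LC^0$ family. Over a one-dimensional base such a family has local continuous selections, \cite[Theorem 1.2]{Mic}.

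Two local selections can be made to agree at a common parameter by multiplying one of them on the right with an element of the centralizer. Concatenating them, we get a continuous path $h_t\in A_t$ defined on $I$. The map $(u,t)\mapsto(h_t(u),t)$ is the desired homeomorphism.
\end{proof}

\begin{cor}\label{cor: near}
Let $G$ act orthogonally on $\Sph^3$. Let $c_s$, $s\in[0,1]$, be a continuous path of equivariant self-maps with $c_0=\id$, each of which is a limit of homeomorphisms. Then the path is a uniform limit of paths of equivariant homeomorphisms starting at $\id$.
\end{cor}

\begin{proof}
Denote the action by $\alpha$. Fix $s$ and let homeomorphisms $f_j$ converge to $c_s$. For $g\in G$ we have
\[
d\bigl(f_j\alpha(g)f_j^{-1},\alpha(g)\bigr)=d\bigl(f_j\alpha(g),\alpha(g)f_j\bigr)\le2d(f_j,c_s).
\]
Theorem~\ref{thm: rigid} gives $h_j\to\id$ with $f_j\alpha f_j^{-1}=h_j\alpha h_j^{-1}$. The homeomorphisms $h_j^{-1}f_j$ are equivariant and converge to $c_s$.

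Choose such approximations at the points of a fine subdivision of $[0,1]$, taking $\id$ at $0$. For consecutive approximations $k,k'$, the map $k'k^{-1}$ is close to the identity. By Theorem~\ref{thm: sieb}, we can join $k$ to $k'$ by a path of equivariant homeomorphisms of small diameter.
\end{proof}

\section{Actions on distance spheres}\label{sec: spheres}
\subsection{Slices of a ball}
Let $X$, $p$ and $R$ be as in Theorem~\ref{thm: bundle}(1) or (2). In the first case we take $R$ so small that the convexity properties of Section~\ref{sec: prel} hold in the compact ball $\bar B_{10R}(p)$. Fix $0<r<R$ and $x\in S_r(p)$. Put $C=\bar B_r(p)$ and
\[
C_t=C\cap S_t(x),\qquad U_t=B_r(p)\cap S_t(x),\qquad Z_t=S_r(p)\cap S_t(x).
\]
Every isometry fixing $p$ and $x$ preserves these sets. We are going to show that the $Z_t$ form a product family of two-spheres. First we find a way to increase $d_x$ without leaving $C$.

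\begin{lem}\label{lem: q}
There is $\epsilon>0$ such that each $y\in C\cap B^*_\epsilon(x)$ admits a point $q\in C\setminus\{y\}$ with the following property. For all $w$ near $y$, the function $d_x$ has initial derivative at least $\frac12$ along the geodesic from $w$ to $q$.
\end{lem}

\begin{proof}
Suppose that the statement fails at points $y_i\in C$ with $t_i=d(x,y_i)\to0$. We may assume that $t_i^{-1}\log_xy_i$ converges to a unit vector $v\in T_xX$. For large $i$ choose $m(i)\to\infty$ with $t_{m(i)}>2t_i$, and let $q_i\in C$ be the point at distance $2t_i$ from $x$ on the geodesic to $y_{m(i)}$. Then $t_i^{-1}\log_xq_i\to2v$.

By assumption, there are points $w_i$ with $d(w_i,y_i)=o(t_i)$ at which the derivative of $d_x$ towards $q_i$ is less than $\frac12$. Prolong the geodesic from $q_i$ to $w_i$ by the length $t_i/2$, to a point $z_i$. By \eqref{eq: log}, every limit point $z$ of $t_i^{-1}\log_xz_i$ satisfies $d(z,v)=\frac12$ and $d(z,2v)=\frac32$. The law of cosines in the cone gives
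\[
|z|^2=2d(z,v)^2-d(z,2v)^2+2=\tfrac14.
\]
Thus $d_x(z_i)/t_i\to\frac12$. By convexity, the derivative of $d_x$ at $w_i$ towards $q_i$ is at least
\[
\frac{d_x(w_i)-d_x(z_i)}{t_i/2},
\]
which tends to $1$. This is a contradiction.
\end{proof}

We decrease $\epsilon$ so that Theorem~\ref{thm: bundle}(1) applies to $B_\epsilon^*(x)$ and $S_r(p)\not\subset B_\epsilon(x)$. For $0<t<\epsilon$, the set $U_t$ is then a three-manifold, and $Z_t$ is nonempty because $S_r(p)$ is connected. Below, $H_c^*$ denotes \v Cech cohomology with compact supports and coefficients in $\Z_2$.

\begin{lem}\label{lem: slice}
For each $t_0\in(0,\epsilon)$ there is $a_0>0$ such that the following hold whenever $|t-t_0|<a_0$, $0<a<a_0$ and $z\in C_t$.
\begin{enumerate}
\item The inclusions $C_t\cap B_a(z)\to C_t\cap B_{3a}(z)$ and $U_t\cap B_a(z)\to U_t\cap B_{3a}(z)$ are null-homotopic.
\item If $z\in Z_t$, then $z$ lies in the closure of $U_t$ and the integral homology $H_*(C_t,C_t\setminus\{z\})$ vanishes.
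\item If $z\in Z_t$, then $H_c^*(C_t\cap B_a(z))\to H_c^*(C_t\cap B_{13a}(z))$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness it suffices to treat points $z$ near a given $y\in C_{t_0}$. Choose $q$ by Lemma~\ref{lem: q}. For $w$ near $y$ and $t$ near $t_0$, define $\sigma_t(w)\in S_t(x)$ by moving $w$ along the geodesic towards $x$ if $d_x(w)\ge t$, and towards $q$ if $d_x(w)\le t$. By convexity, $d_x$ increases with speed at least $\frac12$ along the whole of the second geodesic. Hence $\sigma_t$ is well defined and continuous, and
\begin{equation}\label{eq: move}
d(w,\sigma_t(w))\le2|d_x(w)-t|.
\end{equation}
After shrinking the neighborhoods, $\sigma_t(w)$ lies on the first half of a geodesic from $w$ to a point of $C$. The convexity of $d_p$ yields
\begin{equation}\label{eq: depth}
r-d_p(\sigma_t(w))\ge\tfrac12\bigl(r-d_p(w)\bigr)\qquad\text{for }w\in C.
\end{equation}

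To prove (1), contract along geodesics in the convex set $C\cap B_a(z)$, respectively $B_r(p)\cap B_a(z)$, and compose the contraction with $\sigma_t$. By \eqref{eq: move} and \eqref{eq: depth}, the resulting homotopy stays in the required set.

Now let $z\in Z_t$. Choose a continuous function $\chi:C_t\to[0,4a]$ which equals $4a$ on $B_{13a}(z)$ and vanishes outside $B_{14a}(z)$. For $s\in[0,1]$, define $\Psi_s:C_t\to C_t$ by moving $w$ a distance $s\chi(w)$ towards $p$ and then applying $\sigma_t$. Points with $\chi(w)=0$ stay fixed. Then $\Psi_0=\id$ and
\[
d(w,\Psi_s(w))\le3s\chi(w)\le12a,\qquad r-d_p(\Psi_s(w))\ge\tfrac12s\chi(w).
\]
Consequently, $\Psi_s$ maps $C_t\setminus B_{13a}(z)$ into $C_t\setminus B_a(z)$ for all $s$, and the whole image of $\Psi_1$ lies in $C_t\setminus B_a(z)$. So the inclusion of compact pairs
\[
(C_t,C_t\setminus B_{13a}(z))\to(C_t,C_t\setminus B_a(z))
\]
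induces zero in \v Cech cohomology, which is (3). Moreover, every point which is moved by $\Psi_s$ is sent into $U_t$. Thus $\Psi_s$ preserves $C_t\setminus\{z\}$, while $\Psi_1$ misses $z$ and $\Psi_s(z)\in U_t$ for $s>0$. This gives (2).
\end{proof}

\subsection{The boundaries of the slices}
\begin{prop}\label{prop: product}
The map $d_x:S_r(p)\cap B_\epsilon^*(x)\to(0,\epsilon)$ is a trivial bundle with fiber $\Sph^2$.
\end{prop}

\begin{proof}
\emph{Step 1}: Each $Z_t$ is a closed surface.

By Lemma~\ref{lem: slice}(1), the finite-dimensional compact space $C_t$ is locally contractible. It is a three-manifold at the points of $U_t$, and its local homology vanishes at the points of $Z_t$. So it is a homology three-manifold with boundary $Z_t$. By the theorem of W.~Mitchell, \cite{Mit}, this boundary is a homology two-manifold without boundary. Such a space is a surface, \cite[Chapter IX]{Wil}.

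\emph{Step 2}: The sets $Z_t$ vary continuously in the Hausdorff sense.

Upper semicontinuity follows from compactness. Let $z\in Z_{t_0}$. By Lemma~\ref{lem: slice}(2), the point $z$ lies in the closure of $U_{t_0}$ and is not an interior point of $C_{t_0}$ in the manifold $S_{t_0}(x)$. So every neighborhood of $z$ contains a path in $S_{t_0}(x)$ from a point with $d_p<r$ to a point with $d_p>r$. The product structure of $B_\epsilon^*(x)$ carries this path to all nearby spheres $S_t(x)$, where it has to cross $Z_t$.

\emph{Step 3}: For $t,a$ as in Lemma~\ref{lem: slice} and $z\in Z_t$, with $3a<a_0$, the inclusion $Z_t\cap B_a(z)\to Z_t\cap B_{39a}(z)$ vanishes on reduced $\Z_2$-homology in degrees $0$ and $1$.

For an open set $V\subset X$, consider the cohomology sequence with compact supports of the closed pair $(C_t\cap V,Z_t\cap V)$. Poincar\'e duality in the surface $Z_t\cap V$ and in the three-manifold $U_t\cap V$ turns it into an exact sequence
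\[
H_c^{2-i}(C_t\cap V)\to H_i(Z_t\cap V;\Z_2)\to H_i(U_t\cap V;\Z_2),
\]
which is natural for inclusions of open sets. Take $V_1=B_a(z)$, $V_2=B_{3a}(z)$ and $V_3=B_{39a}(z)$. Suppose that a class in $H_i(Z_t\cap V_1;\Z_2)$ has zero image in $H_i(U_t\cap V_2;\Z_2)$. Then, over $V_2$, it comes from the group on the left. By Lemma~\ref{lem: slice}(3), it vanishes over $V_3$.

By Lemma~\ref{lem: slice}(1), this applies to all classes if $i=1$, and to a subspace of codimension at most one if $i=0$. In the second case, the image in $H_0(Z_t\cap V_3;\Z_2)$ has dimension at most one. Hence $Z_t\cap V_1$ lies in one component of $Z_t\cap V_3$.

\emph{Step 4}: Conclusion.

By Lemma~\ref{lem: surf}, for every sequence $t_j\to t_0$ there are homeomorphisms $Z_{t_0}\to Z_{t_j}$ converging to the inclusion. That is, our proper map is completely regular. A completely regular map onto an interval whose fibers are closed surfaces is a trivial bundle, \cite{DH}. Thus $S_r(p)\cap B_\epsilon(x)$ is the open cone over a closed surface $Z$. Since $S_r(p)$ is a three-manifold, $Z$ has the homology of $\Sph^2$, and so $Z$ is a sphere.
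\end{proof}

\subsection{Local linearity}
\begin{thm}\label{thm: tame}
Let a finite group $G$ act by isometries on $X$ and fix $p$. Then its action on $S_r(p)$ is locally linear for every $r\in(0,R)$.
\end{thm}

\begin{proof}
Let $x\in S_r(p)$. The stabilizer $G_x$ preserves $d_x$. By Proposition~\ref{prop: product}, it acts on $S_r(p)\cap B_\epsilon^*(x)\cong\Sph^2\times(0,\epsilon)$ and preserves the levels. Its action on each level is locally linear by Theorem~\ref{thm: lin}. By Corollary~\ref{cor: family}, we may choose the trivialization so that the action is $\alpha\times\id$ with $\alpha$ orthogonal. The map $(u,t)\mapsto tu$, extended by $x\mapsto0$, identifies $S_r(p)\cap B_\epsilon(x)$ equivariantly with a ball in the representation $\alpha$.
\end{proof}

\section{Linearization}\label{sec: end}
\subsection{Open balls}
\begin{thm}\label{thm: polar}
Let $X$, $p$, $R$ be as in Section~\ref{sec: spheres}, and let a finite group $G$ act by isometries on $X$ and fix $p$. Then there are an orthogonal action of $G$ on $\R^4$ and an equivariant homeomorphism from $B_R(p)$ onto $B_R(0)\subset\R^4$ which carries $d_p$ to the Euclidean norm.
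\end{thm}

\begin{proof}
Theorem~\ref{thm: bundle} identifies $B_R^*(p)$ with $\Sph^3\times(0,R)$. The group preserves the levels, and acts locally linearly on each of them by Theorem~\ref{thm: tame}. Apply Corollary~\ref{cor: family}, pass to polar coordinates, and send $p$ to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: local}]
For $n=4$, apply Theorem~\ref{thm: polar} to the stabilizer of an arbitrary point. For $n<4$, consider the action of $G\times\Z_2$ on $X\times\R^{4-n}$, where $\Z_2$ acts by $-\id$ on the second factor. This action is locally linear. The fixed set of $\Z_2$ is $X$, and it corresponds to an invariant linear subspace in each linear chart centered on $X$.
\end{proof}

\subsection{The ideal boundary}
\begin{proof}[Proof of Theorem~\ref{thm: main}]
First let $n=4$. The group $G$ has a fixed point $p$, \cite[II.2.8]{BH}. By Theorem~\ref{thm: polar}, we may identify $X$ with $\R^4$ so that $G$ acts orthogonally and $d_p$ is the norm. Write $D_m=\bar B_m(p)$. The space $\bar X$ is equivariantly the inverse limit of the nearest point retractions $\pi_m:D_{m+1}\to D_m$, $m\ge1$, see \cite[II.8.5]{BH}.

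We claim that $\pi_m$ is a limit of equivariant homeomorphisms. It is the identity on $D_m$, and
\[
\pi_m\bigl((m+s)u\bigr)=m\,c_s(u),\qquad u\in\Sph^3,\ s\in[0,1],
\]
where $c_s$ represents the geodesic contraction $S_{m+s}(p)\to S_m(p)$. By Theorem~\ref{thm: bundle}(3), Corollary~\ref{cor: near} applies to the path $c_s$. Given $\eta\in(0,1)$, choose a path $k_s$ of equivariant homeomorphisms which is $\eta$-close to $c_s$ and has $k_0=\id$. Define $g(w)=(1-\eta)w$ on $D_m$, and
\[
g\bigl((m+s)u\bigr)=m(1-\eta+\eta s)\,k_s(u).
\]
Then $g:D_{m+1}\to D_m$ is an equivariant homeomorphism, at Euclidean distance at most $2m\eta$ from $\pi_m$. This proves the claim.

By M.~Brown's approximation theorem for inverse limits, \cite{Bro}, we can choose such homeomorphisms $g_m$ so close to $\pi_m$ that
\[
(w_m)_{m\ge1}\longmapsto\lim_{m\to\infty}g_1\circ\dots\circ g_{m-1}(w_m)
\]
is a well defined homeomorphism from the inverse limit onto $D_1$. It is equivariant because all $g_m$ are.

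For $n<4$, apply the result to the action of $G\times\Z_2$ on $X\times\R^{4-n}$ used above. The fixed set of $\Z_2$ in the compactification is $\bar X$. It corresponds to the unit ball of a $G$-invariant linear subspace.
\end{proof}

\subsection{Higher dimensions}
The standard double suspension example shows that the restriction on the dimension is needed.

\begin{exmp}\label{exmp: five}
Let $P$ be the Poincar\'e homology sphere, with a Riemannian metric rescaled to be $\CAT(1)$. Its Euclidean cone $C(P)$ is $\CAT(0)$ and is not a manifold at the vertex. For $n\ge5$, the $\CAT(0)$ space $C(P)\times\R^{n-4}$ is homeomorphic to $\R^n$ by the double suspension theorem, \cite{Can}. The isometric involution $(w,v)\mapsto(w,-v)$ has the fixed set $C(P)$. Hence it is not locally linear.
\end{exmp}

\begin{thebibliography}{LN22}
\bibitem[Arm]{Arm} S. Armentrout, \emph{Cellular decompositions of 3-manifolds that yield 3-manifolds}, Mem. Amer. Math. Soc. 107 (1971).
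\bibitem[Beg]{Beg} E. Begle, \emph{Regular convergence}, Duke Math. J. 11 (1944).
\bibitem[Bin]{Bing} R. H. Bing, \emph{A homeomorphism between the 3-sphere and the sum of two solid horned spheres}, Ann. of Math. 56 (1952).
\bibitem[Bre]{Bre} G. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Bro]{Bro} M. Brown, \emph{Some applications of an approximation theorem for inverse limits}, Proc. Amer. Math. Soc. 11 (1960).
\bibitem[Can]{Can} J. Cannon, \emph{Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. 110 (1979).
\bibitem[Cra]{Cra} R. Craggs, \emph{Small ambient isotopies of a 3-manifold which transform one embedding of a polyhedron into another}, Fund. Math. 68 (1970).
\bibitem[DJ]{DJ} M. Davis and T. Januszkiewicz, \emph{Hyperbolization of polyhedra}, J. Differential Geom. 34 (1991).
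\bibitem[DJL]{DJL} M. Davis, T. Januszkiewicz and J.-F. Lafont, \emph{4-dimensional locally CAT(0)-manifolds with no Riemannian smoothings}, Duke Math. J. 161 (2012).
\bibitem[DL]{DL} J. Dinkelbach and B. Leeb, \emph{Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds}, Geom. Topol. 13 (2009).
\bibitem[DH]{DH} E. Dyer and M.-E. Hamstrom, \emph{Completely regular mappings}, Fund. Math. 45 (1958).
\bibitem[Ed76]{Ed76} A. Edmonds, \emph{Local connectivity of spaces of group actions}, Quart. J. Math. 27 (1976).
\bibitem[Ed79]{Ed79} A. Edmonds, \emph{Deformation of group actions on surfaces}, Amer. J. Math. 101 (1979).
\bibitem[Ed86]{Ed86} A. Edmonds, \emph{A topological proof of the equivariant Dehn lemma}, Trans. Amer. Math. Soc. 297 (1986).
\bibitem[FG]{FG} T. Fujioka and S. Gu, \emph{Topological regularity of Busemann spaces of nonpositive curvature}, arXiv:2504.14455.
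\bibitem[Gif]{Gif} C. Giffen, \emph{The generalized Smith conjecture}, Amer. J. Math. 88 (1966).
\bibitem[Gro]{Gro} M. Gromov, \emph{Hyperbolic manifolds, groups and actions}, in: Riemann surfaces and related topics, Ann. of Math. Stud. 97, 1981.
\bibitem[GK]{GK} K. Grove and H. Karcher, \emph{How to conjugate $C^1$-close group actions}, Math. Z. 132 (1973).
\bibitem[Jak]{Jak} W. Jakobsche, \emph{Approximating homotopy equivalences of surfaces by homeomorphisms}, Fund. Math. 118 (1983).
\bibitem[Kap]{Kap} V. Kapovitch, \emph{Perelman's stability theorem}, Surveys in Differential Geometry XI, 2007.
\bibitem[Kol]{Kol} B. Kolev, \emph{Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere}, Enseign. Math. 52 (2006).
\bibitem[KL]{KL} S. Kwasik and K. B. Lee, \emph{Locally linear actions on 3-manifolds}, Math. Proc. Cambridge Philos. Soc. 104 (1988).
\bibitem[LN19]{LN19} A. Lytchak and K. Nagano, \emph{Geodesically complete spaces with an upper curvature bound}, Geom. Funct. Anal. 29 (2019).
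\bibitem[LN22]{LN22} A. Lytchak and K. Nagano, \emph{Topological regularity of spaces with an upper curvature bound}, J. Eur. Math. Soc. 24 (2022).
\bibitem[LNS]{LNS} A. Lytchak, K. Nagano and S. Stadler, \emph{CAT(0) 4-manifolds are Euclidean}, Geom. Topol. 28 (2024).
\bibitem[McM]{McM} D. R. McMillan, Jr., \emph{Acyclicity in three-manifolds}, Bull. Amer. Math. Soc. 76 (1970).
\bibitem[Mic]{Mic} E. Michael, \emph{Continuous selections II}, Ann. of Math. 64 (1956).
\bibitem[Mit]{Mit} W. Mitchell, \emph{Defining the boundary of a homology manifold}, Proc. Amer. Math. Soc. 110 (1990).
\bibitem[Par]{Par} J. Pardon, \emph{Smoothing finite group actions on three-manifolds}, Duke Math. J. 170 (2021).
\bibitem[Pom]{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.
\bibitem[Sie]{Sie} L. Siebenmann, \emph{Deformation of homeomorphisms on stratified sets}, Comment. Math. Helv. 47 (1972).
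\bibitem[Thu]{Thu} P. Thurston, \emph{CAT(0) 4-manifolds possessing a single tame point are Euclidean}, J. Geom. Anal. 6 (1996).
\bibitem[Wil]{Wil} R. Wilder, \emph{Topology of manifolds}, Amer. Math. Soc. Colloq. Publ. 32, 1949.
\end{thebibliography}

\end{document}
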